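\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\coll}{\operatorname{coll}}
\newcommand{\imp}{\mathit{imp}}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1}:}

\title{Parallel Derandomization with Linear Work and Logarithmic Depth:\\ MIS, Maximal Matching, and Hitting Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Luby's randomized algorithm finds a maximal independent set in $O(\log n)$ depth on a CRCW PRAM. Deterministic algorithms have so far paid for the removal of randomness in work or in depth. Ghaffari and Grunau [FOCS'25] lowered the work to $(m+n)\poly(\log\log n)$ on graphs with $n$ vertices and $m$ edges. Ghaffari and Jiang, and independently Hutton and Melrod, then reached $O(m+n)$. In all three algorithms, the depth is an unspecified power of $\log n$.

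We give deterministic algorithms for maximal independent set and maximal matching with $O(m+n)$ work and $O(\log n)$ depth. With exclusive reads and writes, they have $O(m+n)$ work and $O(\log^2 n)$ depth. Both depth bounds equal those of Luby's randomized algorithm. We also solve the hitting set problem of Ghaffari and Grunau with linear work and $O((\log\log n)^3)$ depth. All of these results follow from one rounding procedure for quadratic objectives, which becomes faster as the instance shrinks.
\end{abstract}

\section{Introduction and Related Work}
How much does it cost to remove the randomness from a parallel algorithm? The standard test case is the maximal independent set (MIS) problem. Recent results show that derandomization need not cost any work here, provided that one accepts a depth well above that of the randomized algorithm. This paper shows that it need not cost any depth either. We first review the model and the earlier bounds, and then state the results and outline the method.

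\subsection{Context}
\paragraph{Parallel Model---Work and Depth} We use the work-depth model~\cite{JaJa92}. The \emph{work} $W$ of an algorithm is its total number of operations, and its \emph{depth} $D$ is its number of parallel steps. On $p$ processors it runs in time $O(W/p+D)$. Thus, an algorithm with linear work has optimal speed-up on up to $W/D$ processors, and the depth determines how far the speed-up extends.

Logarithmic factors in the depth depend on the rules for memory access. Unless stated otherwise, we use the \emph{common} CRCW PRAM, where processors may write to the same cell simultaneously only if they write the same value. This is weaker than the arbitrary CRCW PRAM of~\cite{GG25,GJ26}. The CREW PRAM forbids concurrent writes, and the EREW PRAM also forbids concurrent reads.

\paragraph{State of the Art in Parallel Derandomization} Karp and Wigderson~\cite{KW85} gave the first MIS algorithm of polylogarithmic depth. The randomized algorithms of Luby~\cite{Luby86} and of Alon, Babai, and Itai~\cite{ABI86} have expected depth $O(\log n)$ on a CRCW PRAM and $O(\log^2 n)$ on an EREW PRAM. Searching a pairwise independent sample space makes Luby's algorithm deterministic with the same EREW depth, but on $O(mn^2)$ processors.

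Later algorithms gave up some depth to save work~\cite{Luby93,GS89}. Han~\cite{Han96} obtained $O((m+n)\log n)$ work with $O(\log^{2.5}n)$ depth. With concurrent writes, the depth of his algorithm is $O(\log^{1.5}n)$, as noted in~\cite{Harris19}. Harris~\cite{Harris19} obtained $\tilde O(\log^2 n)$ EREW depth with $(m+n)n^{o(1)}$ work. For maximal matching, Kelsen~\cite{Kelsen94} and Han~\cite{Han95} reached linear work, the latter with $O(\log^3 n)$ depth.

Ghaffari and Grunau~\cite{GG25} used gradual rounding to solve MIS, maximal matching, and a hitting set problem with $(m+n)\poly(\log\log n)$ work, and they asked whether linear work is possible. Ghaffari and Jiang~\cite{GJ26} achieved it for all three problems, and Hutton and Melrod~\cite{HM26} independently achieved it for MIS. These papers bound the depth only by $\poly(\log n)$, and their methods spend depth to save work. The rounding algorithms process the classes of a defective coloring one after another, in each of many rounding steps. The algorithm of~\cite{HM26} splits the graph into $\poly(\log n)$ pieces and solves them one after another.

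\subsection{Our Results}
Graphs are given by adjacency arrays. Our main result is the following.

\begin{theorem}[\textbf{Maximal Independent Set Algorithm}]\label{thm:mis}
A maximal independent set of an $n$-vertex $m$-edge graph can be computed deterministically with $O(m+n)$ work and $O(\log n)$ depth.
\end{theorem}

\begin{theorem}[\textbf{Maximal Matching Algorithm}]\label{thm:mm}
A maximal matching of an $n$-vertex $m$-edge graph can be computed deterministically with $O(m+n)$ work and $O(\log n)$ depth.
\end{theorem}

So both algorithms have optimal speed-up on up to $(m+n)/\log n$ processors. Giving up concurrent access costs the usual logarithmic factor in depth, and nothing in work.

\begin{theorem}[\textbf{Exclusive Memory Access}]\label{thm:erew}
On a CREW PRAM, a maximal independent set and a maximal matching can be computed deterministically with $O(m+n)$ work and $O(\log^2 n)$ depth. The same holds on an EREW PRAM if the two adjacency entries of each edge point to each other.
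\end{theorem}

To our knowledge, these MIS depth bounds were not known for deterministic algorithms even with $(m+n)\poly(\log n)$ work. For the hitting set problem, we reduce the depth from $\poly(\log n)$~\cite{GG25,GJ26} to a power of $\log\log n$.

\begin{theorem}[\textbf{Hitting Set Algorithm}]\label{thm:hit}
Fix constants $\eta\in(0,1)$ and $0<c_1\le c_2$. Let $G=(U\sqcup V,E)$ be a bipartite graph with $n$ vertices and $m$ edges. Suppose we are given $O(\log n)$-bit fixed-point numbers $p_v\in[0,1]$ for $v\in V$ and $\imp_u\ge0$ for $u\in U$, with $\sum_{v\in N_G(u)}p_v\in[c_1,c_2]$ for every $u\in U$. With $O(m+n)$ work and $O((\log\log n)^3)$ depth, one can deterministically compute $S\subseteq V$ and $U_{good}\subseteq U$ such that
\begin{itemize}
\item $\sum_{u\in U_{good}}\imp_u\ge(1-\eta)\sum_{u\in U}\imp_u$, and
\item $1\le|N_G(u)\cap S|\le O(1)$ for every $u\in U_{good}$.
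\end{itemize}
\end{theorem}

\paragraph{A note on the depth bounds} The work bounds above are optimal. The depth in Theorem~\ref{thm:mis} equals the best randomized bound that we know of, but we do not prove a matching lower bound. On an EREW PRAM, Ghaffari and Haeupler~\cite{GH21} reach $O(\log n)$ depth using randomness and $O(m\log^2n)$ work. We leave open whether a deterministic EREW algorithm can do so.

\subsection{Our Technique in a Nutshell}
\paragraph{Warm up---Sampling in a Regular Graph} Suppose that every $u\in U$ has $d$ neighbors in $V$, and we want to imitate sampling $V$ with probability $1/d$. As a first step, we sample a set $S$ with a larger probability $1/q$, and we measure its error by
\[
\sum_{u\in U}\Big(1-\frac qd\,|N_G(u)\cap S|\Big)^2 .
\]
To keep the expected error small, it suffices that \emph{most} pairs of vertices with a common neighbor are sampled independently. If $q\ge\log n$, a family of only $q^{O(1)}$ hash functions achieves this, however large $d$ is. We try all of them at once and keep the best. This takes $mq^c$ work for some constant $c$, and it leaves only about $m/q$ edges.

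The next step can therefore sample at rate $1/q^{1+\beta}$, for a small constant $\beta>0$, and still take only half as much work. The sampling factors grow doubly exponentially, so we finish in $O(1+\log(\log n/\log q))$ steps. Each step has to evaluate sums, and exact summation is too slow. Approximate sums suffice, however, and with a work overhead of $q^{O(1)}$ they take $O(1+\log(\log n/\log q))$ depth.

\paragraph{Hitting Set, Maximal Matching, and Maximal Independent Set} The same scheme handles arbitrary probabilities and sums of products of linear forms. A variable that reaches $0$ or $1$ is absorbed into the constant terms, so the instance always shrinks. One such rounding implements a round of Luby's algorithm. Two further points lead to Theorem~\ref{thm:mis}.
\begin{enumerate}
\item[(1)] After $t$ rounds, the graph has shrunk by a factor of $2^{\Omega(t)}$, so the next rounding can start with $q=2^{\Theta(t)}$. Its depth is then $O(1+\log^2(\log n/t))$. Summed over the $O(\log n)$ rounds, this is $O(\log n)$.
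\item[(2)] In the first $O(\log\log n)$ rounds we must start with $q<\log n$, and the hash family is too large. There we first replace the names of the variables by $O(\log q)$-bit labels that distinguish most of the relevant pairs. An expander reduces the quadratically many pairs to a short list, and each label bit is chosen among the positions of an error-correcting code, all of which are tested at once by word operations.
\end{enumerate}

\paragraph{Related Techniques} Gradual rounding of a quadratic objective, together with enforced shrinkage of the instance, is the framework of Ghaffari and Grunau~\cite{GG25}. It builds on distributed rounding, and our objective for MIS is a variant of that of Faour et al.~\cite{FGGKR23}. Objectives given as products of linear forms appear in~\cite{Luby93,Harris19}, and Czumaj, Davies, and Parter~\cite{CDP21} derandomize MIS by sampling in stages. Giving more processors to a shrinking instance is a classical way to gain speed~\cite{Valiant75}. Our hash family combines the ideas of~\cite{CW79,FKS84}. Linear-work defective colorings are due to~\cite{GJ26,HM26}, and Ghaffari and Jiang also use word-parallel counting to compute theirs; we need a version of much smaller depth. Our contribution is the accelerating rounding procedure, which never processes color classes in sequence, and its use across the rounds of Luby's algorithm.

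\section{Preliminaries}
\subsection{Basic notation and graph representation}
\paragraph{Notation} Let $N=m+n$ be the size of the input graph, which is simple. We assume that $N$ exceeds a large constant. Logarithms are to base $2$. A word has $\Theta(\log N)$ bits. Arithmetic (including multiplication and division), shifts, and bitwise operations take constant time, and hence so does finding the leading bit~\cite{FW93}. A \emph{number} is a nonnegative binary fixed-point number with $O(\log N)$ digits, and a \emph{name} is an integer in $[0,N^2]$. All arrays have length $N^{O(1)}$. Each step of our algorithms is a parallel loop over a known range, so the bounds include processor allocation.

Most subroutines take an integer \emph{budget} $h$, with $1\le h=O(\log N)$. A larger budget trades work for depth, and we express the depth through
\[
\tau(h)=1+\max\Big\{0,\ \log\frac{\log N}{h}\Big\}.
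\]
Thus $\tau(1)=O(\log\log N)$, and $\tau(h)=O(1)$ when $h=\Omega(\log N)$.

\paragraph{Graph Representation} A \emph{segmented array} is divided into consecutive segments, and the first cell of each segment is flagged. A cell may hold a record or be empty. We store a graph with $m'$ edges and no isolated vertices in a segmented array of length at most $4m'$. The segment of a vertex $u$ holds one record $(u,v)$ for each neighbor $v$. Vertices keep their input names in $\{0,\dots,n-1\}$, so a record can look up data about either endpoint in a table indexed by these names.

\subsection{Summation Subroutines}
We use the following result on approximate prefix sums. A detailed proof also appears in~\cite[Appendix A]{KSS26}.

\begin{lemma}[Goldberg and Zwick {\cite[Theorem 4.2]{GZ95}}]\label{lem:gz}
Given integers $a_1,\dots,a_k\in[0,k)$, a common CRCW PRAM can deterministically compute, with $O(k^2)$ work and $O(1)$ depth, integers $b_0=0,b_1,\dots,b_k$ such that $b_j-b_{j-1}\ge a_j$ and $b_j\le(1+1/\log k)(a_1+\dots+a_j)$ for all $j\ge1$.
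\end{lemma}

\begin{lemma}[\textbf{Scanning Lemma}]\label{lem:scan}
Given a segmented array of length $s$ and a budget $h$, the following can be done for all segments at once with $s2^{O(h)}$ work and $O(\tau(h))$ depth.
\begin{enumerate}
\item[(a)] Copy a word from the first cell of the segment to all of its cells.
\item[(b)] Given integers $0\le a_j\le N^{O(1)}$ in its cells, with sum $\Sigma$, compute an integer $T\in[\Sigma,(1+1/h)\Sigma]$ and offsets $o_j$ such that the intervals $[o_j,o_j+a_j)$ lie in $[0,T)$, are disjoint, and appear in the order of their indices.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $g=2^{Ch}$ for a large constant $C$. Cut the array into blocks of $g$ cells, and call the intersection of a block with a segment a \emph{piece}.

We first solve (b) for each piece. By exhaustive comparisons, each cell finds the start of its piece and each piece finds its largest entry $a^*$. Let $u=\max\{1,\lceil a^*/g^2\rceil\}$. Apply Lemma~\ref{lem:gz} to the values $\lceil a_j/u\rceil\le g^2$, padded with zeros to length $g^3$, and multiply the answers by $u$. Rounding up to multiples of $u$ adds at most $g(u-1)\le a^*/g$ to the sum. So the total of the piece is overestimated by a factor of at most $(1+1/g)(1+1/(3\log g))\le1+1/\log g$. This takes $O(1)$ depth and at most $g^c$ work per block, for an absolute constant $c\geq1$.

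If there is only one block, we are done. Otherwise, only the first and last piece of a block can belong to a longer segment. Form an array with two cells per block, holding the totals of these two pieces; if they are the same piece, the second cell holds $0$. Flag the first cell if the block starts with a flag, and the second if the block has several pieces. This array has length at most $4s/g$. Process it recursively with block length $g'$, where $\log g'=\lfloor(1+1/(2c))\log g\rfloor$. Then add the offset of each piece to the offsets of its cells, and pass the totals down. The same recursion solves (a).

The work bound $sg^c$ at least halves from one level to the next, as $(4s/g)(g')^c\le4sg^{c-1/2}$. The values $\log g$ grow geometrically from $Ch$, and the recursion stops once they exceed $\log s$. Hence there are $O(\tau(h))$ levels, and the product of the factors $1+1/\log g$ is $1+O(1/(Ch))\le1+1/h$.
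\end{proof}

We call an application of this lemma a \emph{scan}. We use it in the following ways.
\begin{itemize}
\item \emph{Estimation.} We call $T$ an \emph{upper estimate} of $\Sigma$. The integer $\lceil Th/(h+1)\rceil$ lies in $[\Sigma/(1+1/h),\Sigma]$ and is a \emph{lower estimate}. Fixed-point numbers are handled by scaling. Note that $T=0$ exactly when $\Sigma=0$ and, for $h\ge2$, that $T=1$ exactly when $\Sigma=1$.
\item \emph{Allocation.} The offsets give each cell $j$ a run of $a_j$ cells in a new array of length at most $2\Sigma$. A scan of the new array tells each cell its owner and its rank in the run.
\item \emph{Compaction.} Allocation with $a_j\in\{0,1\}$ moves selected records, in order, into an array of at most twice their number. Each record carries the index of its segment and copies it to the empty cells after it, which restores the flags.
\end{itemize}
Also, the best of $K$ candidates can be selected with $O(K^2)$ work and $O(1)$ depth by comparing all pairs, with ties broken by index.

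\subsection{Defective Coloring}
The next lemma is proved in Appendix~\ref{app:code}. We run its preprocessing once, and do not mention its cost again.

\begin{lemma}[\textbf{Code Lemma}]\label{lem:code}
There is a constant $\rho>0$ such that, after $O(\sqrt N\log N)$ work and $O(\log\log N)$ depth of preprocessing, each name $v$ can be mapped in constant time to a string $\mathcal C(v)$ of $L=O(\log N)$ bits, and the strings of distinct names differ in at least $\rho L$ positions.
\end{lemma}

\begin{lemma}[\textbf{Defective Coloring Lemma}]\label{lem:def}
Consider an array of length $M$ whose nonempty cells hold pairs of distinct names, and let $\lambda\in(0,1/2]$. One can find $O(\log(1/\lambda))$ positions with the following property. If $\chi(v)$ denotes the restriction of $\mathcal C(v)$ to these positions, then at most a $\lambda$ fraction of the pairs $(v,v')$ have $\chi(v)=\chi(v')$. The work is $O((M+\log^2N)\log(1/\lambda))$ and the depth is $O(\log(1/\lambda)(\log\log N)^2)$.
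\end{lemma}
\begin{proof}
We choose the positions one at a time. For each pair not yet separated, form the row $\mathcal C(v)\oplus\mathcal C(v')$. For every other cell, form a zero row. Some column has a one in at least a $\rho$ fraction of the nonzero rows. We estimate all column sums within a factor of $2$ and select the largest estimate. This separates at least a $\rho/2$ fraction of the remaining pairs, so $O(\log(1/\lambda))$ repetitions suffice.

It remains to estimate the column sums with $O(M+L^2)$ work. Split the rows into groups of size $g\in[L^2,2L^2]$, a power of two, padding the last group with zero rows. Represent a vector of $L$ counters of $j$ bits by $j$ strings of length $L$, the $i$th of which holds the $i$th bit of every counter. Two such vectors can be added by the schoolbook method in $O(j)$ bitwise operations. Summing a group along a binary tree thus takes $\sum_jO(jg/2^j)=O(g)$ work and $O(\log^2g)$ depth. Unpacking its $L$ counters takes $O(L\log g)=O(g)$ work and $O(\log g)$ depth. Finally, arrange the counters in one segment per column, and scan with budget $1$.
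\end{proof}

\section{Rounding}
This section proves the rounding result behind all of our theorems.

\paragraph{Instances} Let $V$ be a set of variables with distinct names. A \emph{form} is an affine function of $y\in\mathbb R^V$ whose coefficients and constant term are (nonnegative) numbers. An \emph{instance} consists of probabilities $p_v=2^{-k_v}$, for integers $0\le k_v=O(\log N)$, and an objective
\[
\Phi(y)=P(y)-R(y),\qquad P(y)=\Gamma+\sum_iA_i(y)B_i(y).
\]
Here $\Gamma$ is a number, and $R$, $A_i$, $B_i$ are forms. We require that
\begin{equation}\label{eq:adm}
P(y)\ge2R(y)\qquad\text{for all }y\in\{0,1\}^V.
\end{equation}
Let $a_{iv}$ and $b_{iv}$ be the coefficients of $y_v$ in $A_i$ and $B_i$.

The instance is stored in a segmented array, whose length is its \emph{size}. The term $A_iB_i$ has a segment with one record $(v,k_v,a_{iv},b_{iv})$ for each variable occurring in it, and each cell of the segment knows the two constant terms. One more segment lists the summands of $R$ in the same way. There a variable may have several records, and zero coefficients are allowed. Every variable has at least one record, but records of the same variable need not be linked.

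For $x\in[0,1]^V$, let $\bar P(x)$ and $\bar\Phi(x)$ be the expectations of $P(y)$ and $\Phi(y)$ when the $y_v\in\{0,1\}$ are independent with means $x_v$. Then $\bar\Phi=\bar P-R$, and
\begin{equation}\label{eq:ext}
\bar P(x)=\Gamma+\sum_i\Big(A_i(x)B_i(x)+\sum_va_{iv}b_{iv}\,x_v(1-x_v)\Big).
\end{equation}
Once expanded, $\bar P$ is a multilinear polynomial with nonnegative coefficients, and its quadratic part is $\sum_i\sum_{v\ne v'}a_{iv}b_{iv'}x_vx_{v'}$. Taking expectations in \eqref{eq:adm} gives
\begin{equation}\label{eq:cmp}
0\le R(x)\le\bar\Phi(x)\qquad\text{and}\qquad\bar P(x)\le2\bar\Phi(x).
\end{equation}
So a small relative error in $\bar P$ or in $R$ causes only a small relative error in $\bar\Phi$.

\begin{lemma}[\textbf{Rounding Lemma}]\label{lem:round}
Fix a constant $\eps>0$. Given an instance of size $s$ and a budget $h$, one can deterministically compute $y\in\{0,1\}^V$ such that $\Phi(y)\le(1+\eps)\bar\Phi(p)$, and $y_v=1$ whenever $p_v=1$. Each record of $v$ receives $y_v$. The work is $s2^{O(h)}+O(\log^3N)$. The depth is $O((\log\log N)^3)$, and it is $O(\tau(h)^2)$ if $h\ge\log\log N$.
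\end{lemma}

We first shorten the names, which is needed only for small budgets. We then describe one sampling step, and prove the lemma in Section~\ref{sec:wrap}. For a labeling $\chi$ of the variables, define its \emph{collision weight} by
\[
\coll(\chi)=\sum_i\ \sum_{v\ne v':\ \chi(v)=\chi(v')}a_{iv}b_{iv'}\,p_vp_{v'}.
\]

\subsection{Small Budget Regime}
We use the Margulis--Gabber--Galil expander~\cite[Construction 8.1 and Theorem 8.2]{HLW06}. For every $t$, it is an $8$-regular multigraph on $\mathbb Z_t^2$, given by eight explicit affine permutations. All its nontrivial eigenvalues have absolute value at most $5\sqrt2<8$.

\begin{lemma}[\textbf{Relabeling Lemma}]\label{lem:relabel}
Consider an instance of size $s$, and let $2\le q=2^h<\log N$. One can compute a labeling $\chi:V\to\{0,\dots,q^{O(1)}\}$ with $\coll(\chi)\le q^{-2}\bar P(p)$, such that each record learns the label of its variable. The work is $sq^{O(1)}+O(h\log^2N)$ and the depth is $O(h(\log\log N)^2)$.
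\end{lemma}
\begin{proof}
All scans in this proof have budget $1$. For each term $i$, compute upper estimates $\tilde A_i$ of $\sum_va_{iv}p_v$, $\tilde B_i$ of $\sum_vb_{iv}p_v$, and $\sigma_i$ of its number of records. Let $w_i=\tilde A_i\tilde B_i$, and let $W$ be an upper estimate of $\sum_iw_i$. By \eqref{eq:ext}, $W\le8\bar P(p)$. Terms with $w_i=0$ do not contribute to the collision weight, so we ignore them. If no term is left, a constant labeling works.

\paragraph{Replacing weights by slots} Let $n_i=\sigma_i+\lceil sw_i/W\rceil$, so that $\sum_in_i\le4s$. Let $M_i$ be the least power of $4$ with $M_i\ge4n_i$. Then $M_i\le16n_i$ and $\sum_iM_i\le64s$. Allocate $M_i$ \emph{left slots} and $M_i$ \emph{right slots} to term $i$. Each variable $v$ of the term becomes the owner of
\[
\lceil n_ia_{iv}p_v/\tilde A_i\rceil\text{ left slots}\qquad\text{and}\qquad\lceil n_ib_{iv}p_v/\tilde B_i\rceil\text{ right slots}.
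\]
These requests add up to at most $n_i+\sigma_i\le2n_i$ on each side, so a scan fits them in. The other slots have no owner.

\paragraph{Listing few pairs} Let $\lambda=2^{-15}q^{-2}$, and choose $\kappa=O(h)$ with $(5\sqrt2/8)^\kappa\le\lambda$. Identify each side of term $i$ with $\mathbb Z_t^2$, where $t=\sqrt{M_i}$. Consider the $D=8^\kappa$ compositions $\pi$ of $\kappa$ permutations of the expander. For every $\pi$ and every left slot $z$, put an edge between $z$ and the right slot $\pi(z)$. If its ends have distinct owners, list that pair of owners. At most $64Ds$ pairs are listed in total. Apply Lemma~\ref{lem:def} to them with parameter $\lambda$, and let $\chi$ be the resulting labeling. It has $O(h)$ bits, and each record can evaluate it on its own. Since $D=q^{O(1)}$, the work and depth are as claimed.

\paragraph{Bounding the collision weight} Let $e_i$ be the number of listed pairs of term $i$ with equal labels, so $\sum_ie_i\le64\lambda Ds$. Let $f_i$ count \emph{all} pairs of a left and a right slot of term $i$ whose owners are distinct and have equal labels. By the expander mixing lemma, the number $e(S,T)$ of edges between a set $S$ of left slots and a set $T$ of right slots satisfies
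\[
\Big|\frac{e(S,T)}D-\frac{|S||T|}{M_i}\Big|\le\lambda\sqrt{|S||T|}.
\]
Sum this over the pairs $(S,T)$ obtained by grouping the owned slots by label. By Cauchy--Schwarz, the errors add up to at most $\lambda M_i$. The same holds when we group the slots by owner. Subtracting the second sum from the first gives $f_i/M_i\le e_i/D+2\lambda M_i$.

Variables $v$ and $v'$ own at least $n_i^2a_{iv}b_{iv'}p_vp_{v'}/w_i$ left-right pairs of slots. Therefore term $i$ contributes at most $w_if_i/n_i^2$ to the collision weight. Since $w_i/n_i\le W/s$ and $M_i/n_i\le16$, we get
\[
\coll(\chi)\le\frac{16W}s\sum_i\Big(\frac{e_i}D+2\lambda M_i\Big)\le16\cdot192\,\lambda W\le q^{-2}\bar P(p).\qedhere
\]
\end{proof}

\subsection{One Sampling Step}
\begin{lemma}[\textbf{$1/q$ Sampling}]\label{lem:step}
There are absolute constants $c,h_0\ge1$ for which the following holds. Let $h\ge h_0$ be a budget and $q=2^h$. Given an instance $(\Phi,p)$ of size $s\ge1$, one can fix some variables to $0$ or $1$ and compute an instance $(\Phi',p')$ on the others such that:
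\begin{enumerate}
\item[(I)] every variable with $k_v\le h$ is fixed, those with $k_v=0$ are fixed to $1$, and $p'_v=qp_v$ for every unfixed variable;
\item[(II)] $\Phi(y)\le\Phi'(y)$ for every $y\in\{0,1\}^V$ that agrees with the fixed values;
\item[(III)] $\bar\Phi'(p')\le(1+O(1/h))\bar\Phi(p)$;
\item[(IV)] the new instance has size at most $4s/\sqrt q$.
\end{enumerate}
If $q\ge\log N$, the work is $O(sq^c)$ and the depth is $O(\tau(h))$. Otherwise, the work is $O(sq^c+h\log^2N)$ and the depth is $O(h(\log\log N)^2)$.
\end{lemma}
\begin{proof}
If $q<\log N$, take $\chi$ from Lemma~\ref{lem:relabel}. Otherwise, let $\chi(v)$ be the name of $v$. We claim that, for an absolute constant $c'$, some prime $r\in[q^2,q^{c'}]$ satisfies
\begin{equation}\label{eq:prime}
\coll(\chi\bmod r)\le q^{-2}\bar P(p).
\end{equation}
In the first case, take a prime larger than $q^2$ and all labels, using Bertrand's postulate. In the second case, the difference of two distinct names has at most $2\log N\le2q$ prime divisors. By Chebyshev's bound, $[q^2,q^4]$ contains at least $2q^3$ primes when $h_0$ is large. Under a random one of these primes, each pair collides with probability at most $q^{-2}$. The quadratic part of $\bar P(p)$ is at most $\bar P(p)$, so \eqref{eq:prime} follows by averaging. The algorithm will not need to know $r$.

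\paragraph{Seeds} A \emph{seed} is a triple of integers $(r,\mu,\nu)$ with $0\le\mu,\nu<r\le q^{c'}$. Let $h_v=\min\{h,k_v\}$. Each seed defines a vector $x\in[0,1]^V$ by
\[
x_v=\begin{cases}2^{h_v}p_v&\text{if }\ (\mu\chi(v)+\nu)\bmod r<\lfloor r2^{-h_v}\rfloor,\\0&\text{otherwise.}\end{cases}
\]
All records of $v$ can compute $x_v$ separately, in constant time. Call $v$ and its records \emph{open} if $0<x_v<1$.

\paragraph{A good seed exists} Fix a prime $r\geq q^2$ satisfying \eqref{eq:prime}, and draw $\mu,\nu$ uniformly at random. Then $(1-1/q)p_v\le\E[x_v]\le p_v$. If $\chi(v)\not\equiv\chi(v')\pmod r$, then $x_v$ and $x_{v'}$ are independent, and so $\E[x_vx_{v'}]\le p_vp_{v'}$. For the other pairs, $x_v\le qp_v$ gives $\E[x_vx_{v'}]\le qp_vp_{v'}$. As $\bar P$ is multilinear with nonnegative coefficients,
\[
\E[\bar P(x)]\le\bar P(p)+q\coll(\chi\bmod r)\le(1+1/q)\bar P(p).
\]
Also $\E[R(x)]\ge(1-1/q)R(p)$. By \eqref{eq:cmp}, we conclude that $\E[\bar\Phi(x)]\le(1+3/q)\bar\Phi(p)$.

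A variable can be open only if $k_v>h$, and then it is open with probability at most $1/q$. By Markov's inequality, with probability at least $1-q^{-1/2}$ there are at most $s/\sqrt q$ open records. Since $\bar\Phi\ge0$, some seed with this few open records has
\[
\bar\Phi(x)\le\frac{1+3/q}{1-q^{-1/2}}\,\bar\Phi(p)=(1+O(1/h))\bar\Phi(p).
\]

\paragraph{Selecting a seed} Make one copy of the instance for each of the $q^{O(1)}$ seeds. Using scans with budget $h$, compute for every seed upper estimates of the number of open records, of $R(x)$, and of $\bar P(x)$. For $\bar P(x)$ we use \eqref{eq:ext}, first summing within each term and then over the terms. This overestimates it by a factor of at most $(1+1/h)^3$. By \eqref{eq:cmp}, the difference of the last two estimates is $(1\pm O(1/h))\bar\Phi(x)$.

Among the seeds with an estimated number of at most $2s/\sqrt q$ open records, select one minimizing this difference. The good seed is a candidate. Hence the selected seed has at most $2s/\sqrt q$ open records and satisfies $\bar\Phi(x)\le(1+O(1/h))\bar\Phi(p)$.

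\paragraph{The new instance} Fix each variable that is not open to $x_v$, and set $p'_v=x_v$ for the open ones. This gives (I). After substituting the fixed values, the constant term of each form is a sum of its old constant term and some coefficients. Replace this sum by an upper estimate in $A_i$ and $B_i$, and by a lower estimate in $R$. Terms without open records are now constants. Remove them, and replace $\Gamma$ by an upper estimate of $\Gamma$ plus their sum. For every $y\in\{0,1\}^V$ that agrees with the fixed values, the resulting $P'$ and $R'$ satisfy
\[
P(y)\le P'(y)\le(1+1/h)^3P(y),\qquad\frac{R(y)}{1+1/h}\le R'(y)\le R(y).
\]
So \eqref{eq:adm} still holds, and $\Phi(y)\le\Phi'(y)\le(1+O(1/h))\Phi(y)$. The first inequality is (II), and taking expectations in the second gives (III). Compacting the open records gives (IV).

Apart from the relabeling, we used $O(1)$ scans on arrays of length $sq^{O(1)}$ and one selection among $q^{O(1)}$ candidates. The work and depth bounds follow.
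\end{proof}

\subsection{Wrap Up}\label{sec:wrap}
\begin{proof}[Proof of Lemma~\ref{lem:round}]
Let $h_1$ be the larger of $h$ and a sufficiently large constant depending on $\eps$. Let $h_{j+1}=\lfloor(1+1/(4c))h_j\rfloor$ and $q_j=2^{h_j}$, with $c$ from Lemma~\ref{lem:step}. Apply that lemma with budgets $h_1,h_2,\dots$ until no record is left. Each record carries its original address, and writes its value there when it is fixed. The budgets grow geometrically. By (I), we stop at the latest once $h_j\ge\max_vk_v$, so there are $O(\tau(h))$ steps and all budgets are $O(\log N)$.

The final objective is a constant. By (II) and (III), the resulting $y$ satisfies
\[
\Phi(y)\le\bar\Phi(p)\prod_j\big(1+O(1/h_j)\big)\le\big(1+O(1/h_1)\big)\bar\Phi(p)\le(1+\eps)\bar\Phi(p).
\]
The stored numbers keep $O(\log N)$ digits, because estimating a sum adds no fractional digits and the overestimates multiply to $O(1)$.

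Let $s_j$ be the size before step $j$. By (IV),
\[
s_{j+1}q_{j+1}^c\le4s_jq_j^{-1/2}q_j^{c+1/4}\le s_jq_j^c/2.
\]
Hence $\sum_js_jq_j^c=s2^{O(h)}$. The steps with $q_j<\log N$ have $\sum_jh_j=O(\log\log N)$. Together they add $O(\log^3N)$ work and take $O((\log\log N)^3)$ depth, and they do not occur if $h\ge\log\log N$. The other steps take $O(\tau(h)^2)$ depth in total.
\end{proof}

\section{Hitting Sets}
\begin{proof}[Proof of Theorem~\ref{thm:hit}]
Discard the vertices with $p_v=0$. For a large constant $\kappa$, let $p'_v$ be the least power of two that is at least $\min\{1,\kappa p_v\}$. Define $X_u=\sum_{v\in N_G(u)}y_v$ and $\mu_u=\sum_{v\in N_G(u)}p'_v\le2\kappa c_2$. Expectations refer to independent $y_v$ with means $p'_v$. Let $U_1$ be the set of $u\in U$ that have a neighbor with $p'_v=1$, and let $U_0=U\setminus U_1$.

For $u\in U_0$ we have $\mu_u\ge\kappa c_1$. A scan with constant budget gives a number $\nu_u$ with $|\nu_u\mu_u-1|\le\eta/2$. Set $f_u=(1-\nu_uX_u)^2$. Since $X_u$ has variance at most $\mu_u$,
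\[
\E[f_u]\le\eta^2/4+\nu_u^2\mu_u\le\eta^2/4+4/(\kappa c_1)\le\eta/2
\]
when $\kappa$ is large enough. For $u\in U_1$, set $f_u=\nu X_u$, where the constant $\nu$ is a power of two with $\nu\le\eta/(4\kappa c_2)$. Again $\E[f_u]\le\eta/2$.

Let $I=\sum_u\imp_u$, and compute a number $\Gamma\in[4I,8I]$. Define
\[
P=\Gamma+\sum_{u\in U_0}\imp_u(\nu_uX_u)^2+\sum_{u\in U_1}\imp_u\,\nu X_u,\qquad R=2\sum_{u\in U_0}\imp_u\,\nu_uX_u.
\]
Condition \eqref{eq:adm} holds because $4+z^2\ge4z$. We add a zero-coefficient record to $R$ for every $v$, so that $v$ learns its value. The instance has size $O(N)$. Its objective differs from $\sum_u\imp_uf_u$ by a constant and has expectation at most $9I$. Lemma~\ref{lem:round}, with budget $1$ and $\eps=\eta/18$, thus gives $y$ with
\[
\sum_u\imp_uf_u\le\eta I/2+9\eps I=\eta I.
\]
Let $S=\{v:y_v=1\}$. The vertices with $f_u<1$ have total importance at least $(1-\eta)I$. Each of them has $1\le X_u\le C$, where $C=\max\{8\kappa c_2,1/\nu\}$. Here the lower bound for $u\in U_1$ holds because $p'_v=1$ forces $y_v=1$. Finally, let $U_{good}$ consist of the vertices for which an upper estimate of $X_u$ lies in $[1,2C]$. This includes every vertex with $f_u<1$, and all its members have $1\le X_u\le2C$.
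\end{proof}

\section{Maximal Matching and Maximal Independent Set}
\subsection{Outer Shell}
Both algorithms proceed in rounds, with the same schedule of budgets. At the start, we remove the isolated vertices and copy the adjacency arrays into one segmented array, by an allocation with budget $1$. After each round, we remove the newly isolated vertices and compact the array, using the budget of that round.

\begin{lemma}[\textbf{Scheduling Lemma}]\label{lem:shell}
Suppose that, given a graph with $m'$ edges and a budget $h\ge2$, a round deletes vertices incident to at least $m'/128$ edges. Suppose that it consists of $O(1)$ scans and constant-time parallel steps on arrays of length $O(m')$, and one call to Lemma~\ref{lem:round} of size $O(m')$, all with budget $h$. Then the budgets can be chosen so that all edges are deleted with $O(N)$ work and $O(\log N)$ depth.
\end{lemma}
\begin{proof}
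A round takes $O(m'2^{ch}+\log^3N)$ work, for some constant $c$. Let $\theta=127/128$, and fix a constant $\gamma>0$ with $\theta2^{c\gamma}<1$. Give round $t$ the budget $h_t=2+\lfloor\gamma t\rfloor$. This round starts with at most $\theta^{t-1}m$ edges. So there are $O(\log N)$ rounds, and the total work is
\[
O\Big(N+\sum_t(\theta2^{c\gamma})^tm+\log^4N\Big)=O(N).
\]

There are $O(\log\log N)$ rounds with $h_t<\log\log N$, and together they take $O((\log\log N)^4)$ depth. Every other round takes $O(\tau(h_t)^2)$ depth. This is $O(1)$ for $t>\log N$. For $j\geq0$, at most $2^{-j}\log N$ rounds have $2^{-j-1}\log N<t\le2^{-j}\log N$, and these have $\tau(h_t)=O(j+1)$. The total depth is therefore
\[
O(\log N)+O(\log N)\sum_{j\ge0}(j+1)^22^{-j}=O(\log N).\qedhere
\]
\end{proof}

\paragraph{Common setup of a round} By rounding an upper estimate of its degree, each vertex $v$ obtains a power of two $d(v)\in[\deg(v),4\deg(v)]$. Thus $\sum_vd(v)\le8m'$. Orient each edge as $v\to u$, where $(d(v),v)<(d(u),u)$ lexicographically. Note that
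\begin{equation}\label{eq:del}
\text{any vertex set $Z$ with }\sum_{u\in Z}d(u)\ge m'/16\text{ is incident to at least $m'/128$ edges.}
\end{equation}
Compute a number $\Gamma$ with $9\sum_vd(v)\le\Gamma\le144m'$. In each problem, we will have $\Phi=\Gamma-F$ for a gain function $F$ with $\E[F]\geq0$. Lemma~\ref{lem:round} with $\eps=2^{-14}$ then gives $y$ with
\begin{equation}\label{eq:gain}
F(y)\ge\E[F]-\eps\Gamma\ge\E[F]-m'/64.
\end{equation}

\subsection{Maximal Matching}
\begin{proof}[Proof of Theorem~\ref{thm:mm}]
We describe one round. Each edge $e=(v\to u)$ has a variable $y_e$, with name $vn+u$ and probability $1/(8d_e)$, where $d_e=d(u)$. We say that $e$ is \emph{marked} if $y_e=1$. Define
\[
J=\sum_ed_ey_e,\qquad A_z=\sum_{e\ni z}d_ey_e,\qquad B_z=\sum_{e\ni z}y_e\qquad\text{for each vertex }z.
\]
Set $R=3J$ and $P=\Gamma+\sum_zA_zB_z$. This instance has size $O(m')$, and the segment of $A_zB_z$ is a copy of the adjacency segment of $z$. To check \eqref{eq:adm}, let $X_z$ count the marked edges oriented into $z$. Then $A_zB_z\ge d(z)X_z^2$ and $J=\sum_zd(z)X_z$, so $P-2R\ge\sum_zd(z)(X_z-3)^2\ge0$.

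Since $\sum_zA_z=2J$, the gain is
\[
F=3J-\sum_zA_zB_z=\sum_ed_ey_e\Big(1-\sum_{z\in e}\ \sum_{e'\ni z,\ e'\ne e}y_{e'}\Big).
\]
Every edge at $z$ is marked with probability at most $1/(8d(z))$, so each of the two inner sums has expectation at most $1/8$. Hence $\E[F]\ge\frac34\cdot\frac{m'}8$, and \eqref{eq:gain} gives $F(y)\ge m'/16$.

Let $M$ consist of the marked edges that share no endpoint with another marked edge. One scan finds the vertices with exactly one marked edge, and this determines $M$. In the formula for $F$, an edge of $M$ contributes $d_e$ and every other edge contributes at most $0$. So $\sum_{e\in M}d_e\ge m'/16$. Add $M$ to the output and delete its endpoints. By \eqref{eq:del}, applied to the heads of the edges of $M$, this removes at least $m'/128$ edges.

When no edge is left, the output is a maximal matching. Lemma~\ref{lem:shell} gives the bounds.
\end{proof}

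\subsection{Maximal Independent Set}
\begin{proof}[Proof of Theorem~\ref{thm:mis}]
We describe one round. Each vertex $v$ has a variable $y_v$ with probability $1/(8d(v))$, and is \emph{marked} if $y_v=1$. Let $I$ be the set of marked vertices with no marked out-neighbor. This set is independent. Define
\[
X_u=\sum_{v\to u}\frac{d(v)}{d(u)}\,y_v,\qquad K=\sum_{v\to w}d(v)^2y_vy_w,\qquad F=\sum_ud(u)(2X_u-X_u^2)-2K.
\]

\paragraph{The gain bounds the progress} Let $Z_u\le X_u$ be the part of the sum $X_u$ that comes from vertices in $I$. The quantity $2Z_u-Z_u^2$ is at most $1$, and it is $0$ unless $u$ belongs to the neighborhood $N_G(I)$. Every marked vertex outside $I$ has a marked out-neighbor, so
\[
\sum_ud(u)(X_u-Z_u)=\sum_{v\notin I}y_v\,d(v)\operatorname{outdeg}(v)\le\sum_{v\notin I}y_v\,d(v)^2\le K.
\]
It follows that
\[
\sum_{u\in N_G(I)}d(u)\ge\sum_ud(u)(2Z_u-Z_u^2)\ge\sum_ud(u)(2X_u-X_u^2)-2K=F.
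\]

\paragraph{The expected gain} We have $\E[X_u]=\operatorname{indeg}(u)/(8d(u))\le1/8$, and thus $\sum_ud(u)\E[X_u]=m'/8$. The coefficients of $X_u$ are at most $1$, so $\E[X_u^2]\le\E[X_u]^2+\E[X_u]\le\frac98\E[X_u]$. Moreover, $\E[K]=\sum_{v\to w}d(v)/(64d(w))\le m'/64$. Therefore
\[
\E[F]\ge\frac78\cdot\frac{m'}8-\frac{m'}{32}=\frac{5m'}{64}.
\]

\paragraph{Derandomization} Set $R=2\sum_ud(u)X_u$ and $P=\Gamma+\sum_ud(u)X_u^2+2K$. Then $\Phi=\Gamma-F$, and $P-2R\ge\sum_ud(u)(X_u-2)^2\ge0$. There is one term for each vertex $u$, with a record for each in-neighbor, and one term for each edge, with two records. The form $R$ has one record for each edge, and we add a zero-coefficient record through which each vertex learns its value. So the instance has size $O(m')$, and it can be written directly from the adjacency segments.

By \eqref{eq:gain}, we obtain $y$ with $F(y)\ge m'/16$. Two scans compute $I$ and $N_G(I)$. Add $I$ to the output and delete $I\cup N_G(I)$. By \eqref{eq:del}, this removes at least $m'/128$ edges. Whenever the outer shell removes an isolated vertex, we add that vertex to the output as well.

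A vertex enters the output only when it has no neighbor there, and any other vertex is deleted only when it has one. So the output is a maximal independent set. Lemma~\ref{lem:shell} gives the bounds.
\end{proof}

\subsection{Exclusive Memory Access}
\begin{proof}[Proof of Theorem~\ref{thm:erew}]
The two algorithms use concurrent access in only four ways. We replace each by an EREW procedure of depth $O(\log N)$, with at most a constant factor more work.
\begin{enumerate}
\item[(1)] \emph{Scans.} Use exact segmented prefix sums, which take linear work and $O(\log N)$ depth~\cite{JaJa92}. Exact answers satisfy the guarantees of Lemma~\ref{lem:scan}.
\item[(2)] \emph{Selecting a candidate, or computing an OR.} Use a binary tree.
\item[(3)] \emph{Reading shared parameters or duplicating an array.} Make one copy per reader by repeated doubling. This covers the copies of an instance for the different seeds, and the words from which Lemma~\ref{lem:def} unpacks its counters. In Lemma~\ref{lem:relabel}, give each $\pi$ its own copy of the slots. The reads are then exclusive, because $\pi$ is a permutation.
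\item[(4)] \emph{Looking up data about the endpoints of an edge.} Each vertex copies its data along its own segment, and the two records of each edge exchange what they received. At each compaction, they also exchange their new addresses, which keeps their pointers valid.
\end{enumerate}
Within Lemma~\ref{lem:round}, records of the same variable never need to communicate. The depth thus grows by a factor of $O(\log N)$, and the work stays $O(N)$. Item (4) concerns only reads, so a CREW PRAM does not need the pointers.
\end{proof}

\appendix
\section{A code that can be evaluated in constant time}\label{app:code}
The construction is an integer version of Wozencraft's ensemble of codes.

\begin{proof}[Proof of Lemma~\ref{lem:code}]
Let $b=\lceil(\log N)/8\rceil$, and split each name into $17$ blocks of $b$ bits. Given integers $0\le\alpha<r<2^{b+1}$, encode a block $x$ by the $2b+1$ bits of $(x,\ \alpha x\bmod r)$. Call $(r,\alpha)$ \emph{good} if distinct blocks have encodings at Hamming distance greater than $b/20$. For a good pair, concatenating the $17$ encodings gives the required code, with $L=17(2b+1)$.

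To see that a good pair exists, take a prime $r\in(2^b,2^{b+1})$. Let $\mathcal D$ be the set of sums $\sum_{j=0}^b\delta_j2^j$ with $\delta_j\in\{-1,0,1\}$ and at most $b/20$ nonzero terms. With $H$ the binary entropy function, $H(1/20)<0.29$ gives
\[
|\mathcal D|\le2^{b/20+(b+1)H(1/20)}<2^{b/2}.
\]
Suppose that the encodings of $x\ne x'$ are at distance at most $b/20$. Then $z=x-x'$ belongs to $\mathcal D$ and is nonzero modulo $r$, and $\alpha z\equiv z'\pmod r$ for some $z'\in\mathcal D$. Each such pair $(z,z')$ determines $\alpha$. So at most $|\mathcal D|^2<r$ values of $\alpha$ fail.

To find a good pair, examine all $O(2^{4b})=O(\sqrt N)$ quadruples $(r,\alpha,x,x')$ in parallel. Each Hamming distance takes $O(\log N)$ work and $O(\log\log N)$ depth. Mark the pairs $(r,\alpha)$ that fail, and select the first unmarked one among the $O(N^{1/4})$ candidates.
\end{proof}

\end{document}
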